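\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Reachable states for nonlinear parabolic equations]{On the reachable states for the boundary control of fully nonlinear parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the states that can be reached with one or two smooth boundary controls for the parabolic equation $u_t=F(x,u,u_x,u_{xx})$, where $F$ is real analytic. No smallness is assumed. A state is reachable if and only if it is analytic and an explicit power series built from it extends holomorphically to a square of $\C$, smoothly up to the boundary. The size of the square is the length of the interval in a metric defined by the state itself. Near an equilibrium, the reachable states are those that are holomorphic on the square as functions of their own arclength. The proof rests on a Hopf transform, valid for every such $F$, which turns the equation into the linear heat equation on a moving interval.
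\end{abstract}

\maketitle

\section{Introduction}

Parabolic equations can be steered to their free trajectories in an arbitrarily short time. For the heat equation this goes back to \cite{FR} in dimension one and to \cite{LeR,FI} in higher dimension, and local results are available for semilinear and quasilinear equations \cite{FI,Bec,LZ}. These results do not tell us how to recognize the final value of a controlled solution.

For the heat equation on $(-1,1)$, that question has been settled. Let
\[
Q_L:=\{z\in\C;\ |\re z|+|\operatorname{Im}z|<L\}.
\]
Martin, Rosier and Rouchon \cite{MRR} showed that reachable states are holomorphic on $Q_1$, and that functions holomorphic on a large enough disc are reachable. Dard\'e and Ervedoza \cite{DE} replaced the disc by any neighborhood of $\overline{Q_1}$. After \cite{HKT,Ors}, Hartmann and Orsoni \cite{HO} identified the reachable space for $L^2$ Dirichlet controls with the Bergman space of $Q_1$.

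The nonlinear problem was put forward in \cite[Section 4]{MRR}, together with the suggestion to use the Hopf transform for the Burgers equation. Laurent and Rosier \cite{LaR} proved that small functions holomorphic on a disc of radius about $4.8$ are reachable for analytic semilinear heat equations; see \cite{LRR} for other semilinear equations and \cite{ELT} for a perturbative approach. Ervedoza and Tendani-Soler \cite{ETS} treated small functions holomorphic near $\overline{Q_1}$, as well as balls of $\R^d$. These are sufficient conditions, for small targets and for a linear principal part.

Here we obtain a necessary and sufficient condition, for targets of any size and for the fully nonlinear equation
\be\label{eq}
u_t=F(x,u,u_x,u_{xx}),\qquad x\in I,\ t\in[0,T].
\ee
We assume that $F=F(x,u,p,q)$ is real analytic on an open set $U\subset\R^4$, that $F_q>0$, and that $U$ meets each line parallel to the $q$-axis in an interval or not at all. Examples are the Burgers and Allen--Cahn equations, the porous medium equation $u_t=(u^m)_{xx}$ for $u>0$, and the curve shortening equation $u_t=u_{xx}/(1+u_x^2)$. We consider three situations:
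\begin{enumerate}
\item[(N)] $I=[0,1]$, $u_x(0,t)=0$, and the control acts at $x=1$;
\item[(D)] $I=[0,1]$, $u(0,t)=0$, and the control acts at $x=1$;
\item[(T)] $I=[-1,1]$, and two controls act at $x=\pm1$.
\end{enumerate}
A \emph{trajectory} is a solution $u\in C^\infty(I\times[0,T])$ of \eqref{eq} that satisfies the condition at $x=0$, if there is one. The controls are traces of $u$, so that their type (Dirichlet, Neumann, Robin) plays no role.

Let $\varphi\in C^\infty(I)$ satisfy $(x,\varphi,\varphi',\varphi'')\in U$ on $I$. There is a unique formal solution $\sum_k\varphi_k(x)t^k/k!$ of \eqref{eq} with $\varphi_0=\varphi$. Each $\varphi_k$ is an explicit function of $x,\varphi,\dots,\varphi^{(2k)}$, the first one being $\varphi_1=F(x,\varphi,\varphi',\varphi'')$. We call $\varphi$ a \emph{state} if the compatibility conditions hold: $\varphi_k'(0)=0$ for all $k$ in case (N), $\varphi_k(0)=0$ for all $k$ in case (D), none in case (T). The set of states carries the $C^\infty$ topology. A state is \emph{reachable} if it is the final value of a trajectory.

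Each state defines its own \emph{arclength}
\[
\sigma_\varphi(x):=\int_{x_0}^x F_q\big(\xi,\varphi(\xi),\varphi'(\xi),\varphi''(\xi)\big)^{-1/2}\,d\xi .
\]
The base point is $x_0=0$ in cases (N) and (D). In case (T) it is the midpoint, defined by $\sigma_\varphi(-1)=-\sigma_\varphi(1)$. We set
\[
L=L(\varphi):=\sigma_\varphi(1),\qquad X:=\sigma_\varphi^{-1},\qquad \psi:=\varphi\circ X .
\]
For the curve shortening equation, $\sigma_\varphi$ is the Euclidean arclength of the graph of $\varphi$.

If $R$ is an open rectangle of $\C$, we denote by $A^\infty(R)$ the Fr\'echet space of holomorphic functions on $R$ all of whose derivatives are bounded. Our first result is the following.

\begin{theorem}\label{thm1}
Let $\varphi$ be a state and $L=L(\varphi)$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\varphi$ is reachable.
\item[(ii)] For every small enough $T>0$, there is a nonempty open set of states from each of which $\varphi$ can be reached in time $T$.
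\item[(iii)] $\varphi$ is real analytic on $I\cap(-1,1)$, and
\be\label{series}
\sum_{k\ge0}\Big(\varphi_k(x_0)\frac{z^{2k}}{(2k)!}+\varphi_k'(x_0)\frac{z^{2k+1}}{(2k+1)!}\Big)
\ee
is the Taylor series at $0$ of a function in $A^\infty(Q_L)$.
\end{enumerate}
\end{theorem}

For the heat equation, \eqref{series} is the Taylor series of $\varphi$. In general it cannot be replaced by $\varphi$: the steady states $-2n\tanh(nx)$ of the Burgers equation $u_t=u_{xx}-uu_x$ are reachable and have poles arbitrarily close to $I$, while \eqref{series} is a polynomial of degree one. Nor can one ask in (ii) for all initial states, as the Burgers equation again shows \cite{GI}.

The second result involves only the function $\varphi$. Its local part assumes that
\be\label{equil}
\begin{gathered}
F\text{ extends holomorphically to a neighborhood of }\overline{Q_1}\times\{0\}\subset\C^4,\\
I\times\{0\}\subset U,\qquad F(x,0,0,0)=0,\qquad F_q(x,0,0,0)=1 .
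\end{gathered}
\ee
We write $\Gamma_\varphi(z):=\big(X(Lz)-z,\ \psi(Lz)\big)$ for $z\in I$. Up to a normalization, this is the arclength parametrization of the graph of $\varphi$.

\begin{theorem}\label{thm2}
1. Let $\varphi$ be a state. Assume that $X$ and $\psi$ extend to functions in $A^\infty(Q_L)$, that $X'\neq0$ on $\overline{Q_L}$, and that $F$ extends holomorphically to a neighborhood of $\jmath(\overline{Q_L})$, where $\jmath:=(X,\psi,p,p'/X')$ and $p:=\psi'/X'$. Then $\varphi$ is reachable.

2. Assume \eqref{equil} and let $T>0$. If a trajectory $u$ is close enough to $0$ in $C^\infty(I\times[0,T])$, then $\Gamma_{u(T)}\in A^\infty(Q_1)^2$, and $\Gamma_{u(T)}\to0$ in this space as $u\to0$.

3. Conversely, assume \eqref{equil} and let $T>0$. If $u_0,\varphi$ are states and $(u_0,\Gamma_\varphi)$ is close enough to $0$ in $C^\infty(I)\times A^\infty(Q_1)^2$, then there is a trajectory with $u(0)=u_0$ and $u(T)=\varphi$. It tends to $0$ as $(u_0,\Gamma_\varphi)\to0$.
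\end{theorem}

Thus, in case (T) and under \eqref{equil}, the function $\varepsilon/(x^2+a^2)$ is reachable from $0$ in any given time if $a>1$ and $\varepsilon>0$ is small. If $0<a<1$, it is not the final value of any small trajectory (Corollary \ref{cor}).

Both theorems come from the fact that \eqref{eq} can be linearized. We state this for one control.

\begin{theorem}\label{thm3}
In cases (N) and (D), one can attach to each state $\varphi$ a real function $\Lambda\varphi\in C^\infty([-L(\varphi),L(\varphi)])$, even in case (N) and odd in case (D), whose Taylor series is \eqref{series}, so that the following holds.
\begin{enumerate}
\item If $0<\rho\le\min(L(\varphi),L(\tilde\varphi))$, then $\Lambda\varphi=\Lambda\tilde\varphi$ on $[-\rho,\rho]$ if and only if $\varphi=\tilde\varphi$ on $\{\sigma_\varphi\le\rho\}$. In particular, $\Lambda$ is one-to-one.
\item If $t\mapsto u(t)$ is a smooth curve of states, then $w(s,t):=(\Lambda u(t))(s)$ is smooth on $\{|s|\le L(u(t))\}$, and $u$ is a trajectory if and only if $w_t=w_{ss}$.
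\item Each $\Lambda\varphi$ has a smooth extension $w^0$ to a larger interval such that every smooth real function $w$ of the same parity, $C^{10}$-close to $w^0$, restricts to $\Lambda\tilde\varphi$ for some state $\tilde\varphi$ depending smoothly on $w$.
\end{enumerate}
\end{theorem}

Let us describe the method. As in the flatness approach \cite{MRR14,MRR} and in \cite{GL,LaR}, we regard a solution as determined by its Cauchy data at $x_0$, and we solve \eqref{eq} for $u_{xx}$:
\be\label{side}
u_{xx}=G(x,u,u_x,u_t).
\ee
Here $G=G(x,u,p,r)$ is real analytic on the image $\tilde U$ of $U$ under the diffeomorphism $(x,u,p,q)\mapsto(x,u,p,F)$, and $G_r=1/F_q$. Instead of estimating time derivatives in Gevrey classes, we substitute $s^{2k}/(2k)!$ for $t^k/k!$. Then $\partial_t$ becomes $\partial_s^2$, the product becomes a Volterra convolution, and \eqref{side} becomes a wave equation. The main point is that convolution by a function vanishing at $s=0$ gains one derivative (Lemma \ref{lem:prod}). The wave equation is therefore \emph{semilinear} in the arclength variable, although \eqref{eq} is fully nonlinear. We solve it globally in $s$, starting from $\varphi$, and read $\Lambda\varphi$ on the line $x=x_0$. Solving it in the variable $x$ inverts $\Lambda$.

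Several ingredients are classical. For linear equations, the passage from heat to waves is the transmutation of \cite{Kan}; see also \cite{EZ}, and \cite{LMS} for its relation to Borel summation. The use of exponential weights to solve nonlinear convolution equations globally is taken from Borel summation theory \cite{Cos,CT}. Lemma \ref{lem:wick} uses the rotation argument of Strohmaier and Waters \cite{SW}. Linearization by Volterra series was developed by Vazquez and Krstic \cite{VK} for parabolic equations whose nonlinearity is itself a Volterra series; see \cite{Krs} for hyperbolic equations.

Section \ref{sec:hopf} constructs $\Lambda$ and proves Theorem \ref{thm3}. Sections \ref{sec:nec} and \ref{sec:suf} deal with the necessary and the sufficient conditions. Section \ref{sec:com} contains comments and open questions. The existence results for the wave equation are proved in the appendix.

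\emph{Notations:} We set $J_\rho:=[0,\rho]$ in cases (N), (D), and $J_\rho:=[-\rho,\rho]$ in case (T). We let $\Delta_\rho:=\{(\sigma,s);\ \sigma\in J_\rho,\ |\sigma|+|s|\le\rho\}$. A \emph{smooth family} depends smoothly on a parameter in a compact box. Smooth functions on an interval or a rectangle are extended with Seeley's operator \cite{See}, which is linear and continuous in the $C^\infty$ topology.

\section{A Hopf transform for nonlinear parabolic equations}\label{sec:hopf}

In this section $I$ may be any interval $[0,\ell]$ in cases (N), (D). In case (T) it may be any compact interval, and $x_0$ any interior point. Then $L(\varphi)$ denotes the largest $\rho$ such that $J_\rho\subset\sigma_\varphi(I)$.

\subsection{An algebra of even functions}
Fix $S_0>0$. For $0<S\le S_0$, let $\A_j$ be the space of even complex functions of class $C^j$ on $[-S,S]$, with the norm
\[
\|f\|_j:=\max_{i\le j}\ \sup_{|s|\le S}e^{-\gamma s^2}|f^{(i)}(s)|,\qquad\gamma\ge0.
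\]
The constants in this subsection depend neither on $S$ nor on $\gamma$. Define
\[
f\star g:=f(0)g+T_fg,\qquad (T_fg)(s):=s\int_0^s k_f(s^2-\xi^2)g(\xi)\,d\xi,
\]
where
\[
k_f(y):=\frac1\pi\int_0^\pi f''(\sqrt y\cos\theta)\sin^2\theta\,d\theta .
\]
The value of $f\star g$ at $s$ involves only the values of $f,g$ on $[-|s|,|s|]$.

\begin{lemma}\label{lem:prod}
On smooth even functions, $\star$ is a commutative and associative product with unit $1$, and $(f\star g)''=f''\star g+f\star g''$. The map $f\mapsto\sum_kf^{(2k)}(0)t^k/k!$ sends $\star$ to the product of formal series. Furthermore,
\begin{gather}
\|T_fg\|_1\le C\|f\|_4\|g\|_0,\qquad \|T_f(g'')\|_0\le C\|f\|_4\|g\|_1,\label{low}\\
\|T_fg\|_j\le C_j\|f\|_j\|g\|_{j-1}\qquad(j\ge7).\label{gain}
\end{gather}
\end{lemma}

\begin{proof}
Since $f'''(0)=0$, we have $|k_f(y)|+|k_f'(y)|\le Ce^{\gamma y}\|f\|_4$. Moreover, $e^{\gamma(s^2-\xi^2)}e^{\gamma\xi^2}=e^{\gamma s^2}$. The first estimate in \eqref{low} follows by differentiation. The second one follows by an integration by parts, as $g'(0)=0$.

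Let $e_n(s):=s^{2n}/(2n)!$. For $i\ge1$ one finds $k_{e_i}(y)=y^{i-1}/(2^{2i-1}(i-1)!\,i!)$, and Euler's Beta integral gives
\[
e_i\star e_n=\binom{i+n}{i}e_{i+n}.
\]
Thus $e_n\mapsto t^n/n!$ is an isomorphism from the even polynomials onto $\C[t]$, which sends $\partial_s^2$ to $\partial_t$. This proves the algebraic statements for even polynomials. These are dense in each $\A_j$, so it only remains to prove \eqref{gain} for polynomials.

We may assume $f(0)=0$. For $\epsilon\in\{0,1\}$ and $2n+\epsilon\le j$,
\[
\partial_s^{2n+\epsilon}(f\star g)=\sum_{i=0}^n\binom ni\partial_s^\epsilon\big(f^{(2i)}\star g^{(2n-2i)}\big).
\]
By \eqref{low}, the term $i=0$ is bounded by $C\|f\|_4\|g\|_{j-1}$. For the other terms we use $\|h_1\star h_2\|_\epsilon\le C\|h_1\|_4\|h_2\|_\epsilon$. If $1\le i\le n-2$, this gives $C\|f\|_j\|g\|_{j-2}$. If $i\ge n-1$, we exchange the factors and obtain $C\|g\|_6\|f\|_j$.
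\end{proof}

Hence $\A_j$ is a commutative Banach algebra for $j\ge7$. It is generated by $e_1$, and the $n$-th power $n!\,e_n$ of $e_1$ satisfies $\|n!\,e_n\|_j^{1/n}\to0$. So the only character is $f\mapsto f(0)$, and the spectrum of $f$ is $\{f(0)\}$.

If $\Phi$ is holomorphic on an open set $\mathcal O\subset\C^d$ and $V\in\A_j^d$ satisfies $V(0)\in\mathcal O$, we may therefore define
\be\label{calc}
\Phi^\star(V):=\sum_\alpha\frac{\partial^\alpha\Phi(V(0))}{\alpha!}(V-V(0))^{\alpha}
=\frac1{(2\pi i)^d}\oint\Phi(\zeta)\prod_{n=1}^d(\zeta_n-V_n)^{-1}\,d\zeta .
\ee
Powers, products and inverses are taken for $\star$, and the integral is over a small torus around $V(0)$. \emph{There is no restriction on the size of $V$.} The map $\Phi^\star$ is holomorphic, with differential $Z\mapsto\sum_n(\partial_n\Phi)^\star(V)\star Z_n$. It commutes with restrictions, with real dilations of $s$, and with the passage to formal series. For smooth $V$,
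\be\label{chain}
\partial_s^2\,\Phi^\star(V)=\sum_n(\partial_n\Phi)^\star(V)\star V_n''.
\ee
We set $\Phi^\sharp(V):=\Phi^\star(V)-\sum_n\partial_n\Phi(V(0))V_n$.

\begin{lemma}\label{lem:para}
For $j\ge8$, the map $\Phi^\sharp$ is holomorphic from $\{V\in\A_j^d;\ V(0)\in\mathcal O\}$ into $\A_{j+1}$, and
\be\label{tame}
\|\Phi^\sharp(V)\|_{j+1}\le C\Big(\|\Phi^\star(V)\|_{j-1}+\sum_n\|(\partial_n\Phi)^\star(V)\|_{j-1}\|V_n\|_j\Big).
\ee
Let $V^0$ be of class $C^j$ on $[-S_0,S_0]$, with $V^0(0)\in\mathcal O$. There are $\delta,M>0$, independent of $S$ and $\gamma$, such that $\Phi^\sharp$ is bounded by $M$ and $M$-Lipschitz from $\{\|V-V^0\|_j\le\delta\}$ into $\A_{j+1}$. They are uniform when $V^0$ and $\Phi$ vary in compact families.
\end{lemma}

\begin{proof}
By \eqref{chain}, $\partial_s^2\Phi^\sharp(V)=\sum_nT_{(\partial_n\Phi)^\star(V)}V_n''$ for smooth $V$. The first assertions follow from \eqref{gain} at the index $j-1$, and density.

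On a fixed torus around $V^0(0)$, the resolvents $(\zeta_n-V_n^0)^{-1}$ are bounded for $S=S_0$, $\gamma=0$, hence uniformly in $S$ and $\gamma$. A Neumann series in \eqref{calc} then bounds $\Phi^\star$ and the $(\partial_n\Phi)^\star$ on a ball of uniform radius. By \eqref{tame}, $\Phi^\sharp$ is bounded there. By Cauchy's inequality, it is Lipschitz on the ball of half that radius.
\end{proof}

\subsection{The wave equation}
The counterpart of \eqref{side} is
\be\label{wave}
B_{xx}=G^\star(x,B,B_x,B_{ss}),
\ee
where $B(x,s)$ is smooth and even in $s$, and $x$ is regarded as a constant function of $s$. Its \emph{boundary condition} is $B_x(0,s)=0$ in case (N) and $B(0,s)=0$ in case (D). There is none in case (T). Passing to formal series, we see that a real solution with $B(\cdot,0)=\varphi$ satisfies
\be\label{jets}
\partial_s^{2k}B(x,0)=\varphi_k(x)\qquad\text{for all }k\ge0.
\ee

Let us use the variable $\sigma=\sigma_\varphi(x)$, and keep the letter $B$. With $\psi_k:=\varphi_k\circ X$, the problem becomes
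\be\label{norm}
\begin{gathered}
B_{\sigma\sigma}=H^\star(\sigma;\,B-\psi_0,\,B_\sigma-\psi_0',\,B_{ss}-\psi_1),\\
B(\sigma,0)=\psi_0(\sigma),\qquad B_{ss}(\sigma,0)=\psi_1(\sigma),
\end{gathered}
\ee
where $\star$ acts on the last three arguments and
\[
H(\sigma;\zeta):=X'^2\,G\Big(X,\psi_0+\zeta_1,\frac{\psi_0'+\zeta_2}{X'},\psi_1+\zeta_3\Big)+\frac{X''}{X'}(\psi_0'+\zeta_2).
\]
Since $X'^2=F_q=1/G_r$ along $\varphi$, we have
\be\label{datum}
H(\sigma;0)=\psi_0''(\sigma),\qquad \partial_{\zeta_3}H(\sigma;0)=1 .
\ee

We shall need \eqref{norm} with complex coefficients. Let $J$ be an interval $[0,\ell]$ in cases (N), (D), and a compact interval with $0$ in its interior in case (T). A \emph{datum} is a triple $(\psi_0,\psi_1,H)$ of smooth complex functions that satisfies \eqref{datum} on $J$, with $H$ holomorphic in $\zeta$ on a fixed polydisc around $0$. By \eqref{datum}, \eqref{norm} has a unique formal solution $\sum_k\psi_k(\sigma)e_k(s)$. The datum is \emph{compatible} if this series satisfies the boundary condition.

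\begin{lemma}\label{lem:uniq}
Let $Y$ be smooth and even in $s$ on $\{\sigma\in J,\ |\sigma|+|s|\le\rho\}$. Assume that
\[
Y_{\sigma\sigma}=\alpha\star Y+\beta\star Y_\sigma+\vartheta\star Y_{ss},
\]
with coefficients smooth and even in $s$, and $\vartheta(\sigma,0)=1$. Then $Y=0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $J\supset J_\rho$, $Y(\sigma,0)=0$, and $Y$ satisfies the boundary condition;
\item[(b)] $Y(0,s)=Y_\sigma(0,s)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E:=|Y|+|Y_\sigma|+|Y_s|$. By \eqref{low},
\[
|Y_{\sigma\sigma}-Y_{ss}|(\sigma,s)\le C\sup_{|\xi|\le|s|}E(\sigma,\xi).
\]
In case (a), let $m(y)$ be the supremum of $E$ over the part of the domain where $|s|\le y$. We have $Y_s(\sigma,0)=0$ by parity. D'Alembert's formula, after an even or odd reflection in $\sigma$ in cases (N), (D), gives $m(y)\le C\int_0^ym$. In case (b), the same inequality holds for the supremum over $|\sigma|\le y$. Gronwall's lemma concludes.
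\end{proof}

\begin{proposition}\label{prop:direct}
1. For any $S>0$ and any smooth family of data, \eqref{norm} has a smooth family of solutions on $J\times[-S,S]$. They are real for real data, and they satisfy the boundary condition whenever the datum is compatible.

2. Let $J\supset J_\rho$. For a compatible datum, the solution in $\Delta_\rho$ satisfying the boundary condition is unique. If a sequence of smooth families of compatible data converges in $C^\infty$, then the corresponding families of solutions converge in $C^\infty$ on $\Delta_\rho$.
\end{proposition}

To recover $\varphi$ from $B(x_0,\cdot)$ and $B_x(x_0,\cdot)$, we have to treat $X$ as an unknown. Fix a holomorphic extension of $G$, and set $G_\lambda(x,u,p,r):=G(x,u,p,r/\lambda^2)$ for $\lambda\in\C\setminus\{0\}$. We look for complex functions $X(\sigma)$, $\kappa(\sigma)$, $B(\sigma,s)$, $P(\sigma,s)$, smooth and even in $s$, such that
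\be\tag{$S_\lambda$}
\begin{gathered}
X'=\kappa,\qquad B_\sigma=\kappa P,\qquad P_\sigma=\kappa\,G_\lambda^\star(X,B,P,B_{ss}),\\
\kappa^2\,\partial_rG_\lambda(X,B,P,B_{ss})\big|_{s=0}=1 .
\end{gathered}
\ee
For real solutions with $\kappa>0$, the system $(S_1)$ is just \eqref{wave} written in the arclength of $B(\cdot,0)$. If $\varrho\neq0$ is real and $(X,\kappa,B,P)$ solves $(S_\lambda)$, then
\be\label{scale}
\big(X(\varrho\sigma),\ \varrho\kappa(\varrho\sigma),\ B(\varrho\sigma,\varrho s),\ P(\varrho\sigma,\varrho s)\big)\quad\text{solves }(S_{\varrho\lambda}).
\ee
The \emph{Cauchy data} are the values of $(X,\kappa,B,P)$ at $\sigma=0$. They are assumed to be smooth and to satisfy the last equation of $(S_\lambda)$.

\begin{proposition}\label{prop:side}
Let $J$ be any compact interval containing $0$, and let $0<S'<S$.

1. A solution of $(S_\lambda)$ on $\{\sigma\in J,\ |\sigma|+|s|\le\rho\}$ is determined by its Cauchy data on $[-\rho,\rho]$.

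2. For Cauchy data on $[-S,S]$, there is a solution on $[-\varepsilon,\varepsilon]\times[-S',S']$ for some $\varepsilon>0$.

3. Let a solution of $(S_{\lambda_0})$ on $J\times[-S,S]$ be given. If $\lambda$ is close to $\lambda_0$, and the Cauchy data are close in $\C^2\times\A_{10}\times\A_9$ to the given ones, then $(S_\lambda)$ has a solution on $J\times[-S',S']$. It equals the given solution when $\lambda$ and the data are unchanged, and it is real if $G$, $\lambda$, $\lambda_0$, the data and the given solution are real. For every $m\ge10$, it is the restriction of a holomorphic function of $\lambda$ and of the data in $\C^2\times\A_m\times\A_{m-1}$, with values in $C(J;\C^2\times\A_m\times\A_{m-1})$.
\end{proposition}

In part 3, the equation converts regularity in $s$ into regularity in $\sigma$. Hence the solution depends continuously on the data in the $C^\infty$ topology, and smooth families of data give smooth families of solutions.

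\subsection{The transform and its inverse}
The \emph{trace} of a solution of \eqref{wave} is
\[
\tr B(s):=B(x_0,s)+\int_0^sB_x(x_0,\xi)\,d\xi .
\]
Its even and odd parts determine $B(x_0,\cdot)$ and $B_x(x_0,\cdot)$. The boundary condition means that $\tr B$ is even in case (N) and odd in case (D). We call this \emph{the right parity}; it is no condition in case (T).

For a state $\varphi$, let $B$ be the solution of \eqref{wave} with $B(\cdot,0)=\varphi$ given by Proposition \ref{prop:direct}, and put
\[
\Lambda\varphi:=\tr B\quad\text{on }[-L(\varphi),L(\varphi)].
\]
This is well defined, by uniqueness in $\Delta_{L(\varphi)}$. By \eqref{jets}, its Taylor series is \eqref{series}. For $\rho<L(\varphi)$, the restriction of $\Lambda\varphi$ to $[-\rho,\rho]$ depends continuously on $(x_0,\varphi)$, and the same holds for smooth families of states.

If $u(t)$ is a smooth curve of states, we extend it slightly beyond the controlled endpoints. Locally in $t$, the corresponding data are then defined on a fixed interval $J\supset\sigma_{u(t)}(I)$. Proposition \ref{prop:direct} provides a smooth family $B(x,s,t)$, so that $\Lambda u(t)$ is smooth in $(s,t)$.

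\begin{lemma}\label{lem:conj}
Let $B(x,s,t)$ be a smooth family of real solutions of \eqref{wave} on $I\times[-S,S]$ satisfying the boundary condition. Let $u:=B|_{s=0}$ and $w:=\tr B$. Fix $t$ and $\rho\le S$.
\begin{enumerate}
\item[(a)] If $\rho\le L(u(t))$ and \eqref{eq} holds at time $t$, then $w_t=w_{ss}$ on $[-\rho,\rho]$ at time $t$.
\item[(b)] If $w_t=w_{ss}$ on $[-\rho,\rho]$ at time $t$, then \eqref{eq} holds at time $t$ at the points where $|\sigma_{u(t)}|\le\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply $\partial_t$ and $\partial_s^2$ to \eqref{wave}. By \eqref{chain}, both $B_t$ and $B_{ss}$ solve
\[
Y_{xx}=G_u^\star\star Y+G_p^\star\star Y_x+G_r^\star\star Y_{ss},
\]
the coefficients being evaluated at $(x,B,B_x,B_{ss})$. So does $Y:=B_t-B_{ss}$, and $Y$ satisfies the boundary condition. In the variable $\sigma_{u(t)}$, this equation is of the form treated in Lemma \ref{lem:uniq}. It remains to observe that
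\[
Y(x,0,t)=u_t-F(x,u,u_x,u_{xx}),\qquad \tr Y=w_t-w_{ss}.\qedhere
\]
\end{proof}

We now construct a local inverse. Fix a real solution of $(S_1)$ on $J_\rho\times[-S,S]$, with $\rho<S'<S$, which comes from a solution of \eqref{wave} satisfying the boundary condition. Let $w^0$ be its trace. Assume that the range of $X$ contains in its interior the controlled endpoints of a slightly larger interval $I'$, which itself contains those of $I$ in its interior.

Let $w$ be smooth, real, of the right parity and $C^{10}$-close to $w^0$. In case (T) we also allow a small change of $x_0$. These determine Cauchy data, with $X(0)=x_0$ and $\kappa(0)>0$. With the solution given by Proposition \ref{prop:side}, we put
\[
\Psi(w):=B(X^{-1}(\cdot),0)\quad\text{on }I'.
\]
By \eqref{jets}, this is a state, and its arclength is $X^{-1}$. The map $\Psi$ is continuous in the $C^\infty$ topology and sends smooth families to smooth families. The uniqueness statements above and Lemma \ref{lem:conj} give the following properties.
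\begin{enumerate}
\item[($\Psi1$)] $\Lambda\Psi(w)$ is a restriction of $w$.
\item[($\Psi2$)] Let $\varphi$ be a state on an interval containing $I$. If $\Lambda\varphi=w$ on $[-\rho',\rho']$, where $\max_I|\sigma_\varphi|\le\rho'\le\min(\rho,L(\varphi))$, then $\Psi(w)=\varphi$ on $I$.
\item[($\Psi3$)] Let $w(t)$ be a smooth curve and $u(t):=\Psi(w(t))$. If at some time $w_t=w_{ss}$ for $|s|\le\max_I|\sigma_{u(t)}|$, then \eqref{eq} holds on $I$ at that time.
\end{enumerate}
This construction applies around any state $\varphi$ on $I$, with $x_0$ its midpoint in case (T), and with $S$ as large as we wish. Indeed, we extend $\varphi$ smoothly beyond the controlled endpoints and apply Proposition \ref{prop:direct} on $J_\rho$, with $\rho$ slightly larger than $L(\varphi)$. Then $w^0$ extends $\Lambda\varphi$, and $\Psi(w^0)=\varphi$ on $I$.

\begin{proof}[Proof of Theorem \ref{thm3}]
In (1), the ``if'' part is the uniqueness in Proposition \ref{prop:direct}, and the ``only if'' part is the uniqueness in Proposition \ref{prop:side}. Assertion (2) is Lemma \ref{lem:conj} with $\rho=L(u(t))$. For (3), take $\tilde\varphi=\Psi(w)|_I$ and use ($\Psi1$).
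\end{proof}

\section{Necessary conditions for reachability}\label{sec:nec}

From now on, $I$ is as in the introduction, $x_0$ is the base point of the target $\varphi$, and $L=L(\varphi)$. We translate time so that trajectories are defined on $[-T,0]$. We start with a version, for a moving boundary, of the classical argument used in \cite[Section 2]{MRR}.

\begin{lemma}\label{lem:ext}
Let $c\ge0$ and $cT<L$. Let $w$ be smooth and satisfy $w_t=w_{ss}$ on $\{-T\le t\le0,\ |s|\le L-c|t|\}$. Then $w(\cdot,0)\in A^\infty(Q_L)$, and the map $w\mapsto w(\cdot,0)$ is continuous, locally uniformly in $L$.
\end{lemma}

\begin{proof}
Extend $w$ to a smooth function on $\R\times[-T,0]$ with compact support, and let $f:=w_t-w_{ss}$. With $K(z,\tau):=(4\pi\tau)^{-1/2}e^{-z^2/(4\tau)}$, we have for real $z$
\[
\partial_s^nw(z,0)=\int K(z-\xi,T)\,\partial_s^nw(\xi,-T)\,d\xi+\int_0^T\!\!\int K(z-\xi,\tau)\,\partial_s^nf(\xi,-\tau)\,d\xi\,d\tau .
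\]
If $z\in Q_L$ and $\xi_*$ is real with $|\xi_*|\ge L$, then $\re(z-\xi_*)^2\ge0$. Each point $\xi$ in the support of $f(\cdot,-\tau)$ lies within $c\tau$ of such a $\xi_*$, and in a bounded set. Hence $\re(z-\xi)^2\ge-C\tau$ and $|K(z-\xi,\tau)|\le C\tau^{-1/2}$. The right-hand side is therefore holomorphic and bounded on $Q_L$, for every $n$.
\end{proof}

\begin{corollary}\label{cor:nec}
If $\varphi$ is reachable, then $\Lambda\varphi\in A^\infty(Q_L)$.
\end{corollary}

\begin{proof}
Let $u$ be a trajectory with $u(0)=\varphi$. The function $t\mapsto L(u(t))$ is Lipschitz, so that $L(u(t))\ge L-c|t|$ for some $c$. Apply Lemmas \ref{lem:conj}(a) and \ref{lem:ext} to $w=\Lambda u$ on a short time interval.
\end{proof}

To pass from $\Lambda\varphi$ to $\varphi$, we solve $(S_\lambda)$ along the rays of the complex plane. We write
\be\label{bd}
\Lambda\varphi(s)=b(s)+\int_0^sd(\xi)\,d\xi,\qquad b,\ d\text{ even},
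\ee
and we set $\mathcal K:=\overline{Q_1}\setminus Q_{1/2}$.

\begin{proposition}\label{prop:back}
Let $\varphi$ be a state with $\Lambda\varphi\in A^\infty(Q_L)$. Then $\varphi$ is real analytic on $I\cap(-1,1)$.

Assume \eqref{equil} in addition. If $(\varphi,\Lambda\varphi(L\,\cdot))$ is close to $0$ in $C^\infty(I)\times A^\infty(Q_1)$, then $\Gamma_\varphi\in A^\infty(Q_1)^2$, and $\Gamma_\varphi$ tends to $0$ with this pair.
\end{proposition}

\begin{proof}
Let $\kappa_0:=X'(0)$. We call $\lambda\in Q_L\setminus\{0\}$ \emph{good} if, for some $S>1$ with $S\lambda\in Q_L$, the system $(S_\lambda)$ has a solution $(X^\lambda,\kappa^\lambda,B^\lambda,P^\lambda)$ on $[0,1]\times[-S,S]$ with Cauchy data
\be\label{raydata}
\big(x_0,\ \lambda\kappa_0,\ b(\lambda s),\ d(\lambda s)\big).
\ee
For such $\lambda$ we put $\Theta(\lambda):=(X^\lambda(1),B^\lambda(1,0))$. By parts 1 and 3 of Proposition \ref{prop:side}, $\Theta$ is well defined, the set of good points is open, and $\Theta$ is holomorphic on it. By \eqref{scale}, if $\lambda$ is good and $0<\varrho\le1$, then $\varrho\lambda$ is good and
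\be\label{homog}
\Theta(\varrho\lambda)=\big(X^\lambda(\varrho),B^\lambda(\varrho,0)\big).
\ee

By part 2 of Proposition \ref{prop:side} and \eqref{scale}, each ray from the origin contains a good point. By compactness of the circle, a punctured disc around $0$ consists of good points. By \eqref{homog}, $\Theta$ is bounded near $0$, so it extends holomorphically to $0$.

Applying \eqref{scale} to the real solution that defines $\Lambda\varphi$, we see that every $\lambda\in J_L$ with $0<|\lambda|<L$ is good, with $\Theta(\lambda)=(X(\lambda),\psi(\lambda))$. Thus $X$ and $\psi$ are real analytic on $J_L\cap(-L,L)$. Since $X'>0$, the first assertion follows.

Assume now \eqref{equil}. By the implicit function theorem, $G$ is holomorphic near $\overline{Q_1}\times\{0\}$, and we run the above argument with this extension. For each $z\in\mathcal K$, the system $(S_z)$ has the solution $(z\sigma,z,0,0)$ on $[0,1]\times[-3,3]$. As $\varphi\to0$, we have $x_0\to0$, $L\to1$ and $\kappa_0\to1$. Extend $b$ and $d$ to smooth even functions on $\C$, small in $C^\infty$. The data \eqref{raydata} with $\lambda=Lz$ then converge to $(0,z,0,0)$, smoothly in $(z,s)\in\mathcal K\times[-3,3]$.

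By part 3 of Proposition \ref{prop:side} and the compactness of $\mathcal K$, the points $Lz$ with $z\in\mathcal K\cap Q_1$ are good. Moreover, all derivatives of $\Theta(Lz)-(z,0)$ are bounded on the interior of $\mathcal K$ and tend to $0$ uniformly. Consequently all of $Q_L\setminus\{0\}$ is good, and $\Theta(Lz)-(z,0)$ is a holomorphic extension of $\Gamma_\varphi$ to $Q_1$. The maximum principle, applied to its derivatives, completes the proof.
\end{proof}

Corollary \ref{cor:nec} and Proposition \ref{prop:back} prove the implication (i)$\Rightarrow$(iii) of Theorem \ref{thm1}.

\begin{proof}[Proof of Theorem \ref{thm2}, part 2]
Extend $u$ linearly to a fixed, slightly larger interval. As $u\to0$, the transform $w$ of this extension tends to $0$ in $C^\infty([-\rho,\rho]\times[-T,0])$ for some fixed $\rho>1$. Also $L\to1$, and $L(u(t))\ge L-|t|$ for $u$ small. By Lemma \ref{lem:conj}(a), $w$ solves the heat equation for $|s|\le L-|t|$. Lemma \ref{lem:ext}, applied on a time interval of length $\min(T,1/2)$, shows that $\Lambda\varphi(L\,\cdot)\to0$ in $A^\infty(Q_1)$, where $\varphi=u(0)$. We conclude by Proposition \ref{prop:back}.
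\end{proof}

\section{Sufficient conditions for reachability}\label{sec:suf}

\subsection{Holomorphic states have holomorphic transforms}

\begin{proposition}\label{prop:forth}
Let $\varphi$ be a state and $0<\rho\le L$. Let $R$ be an open rectangle containing $0$, with $\overline R\cap[0,\infty)=[0,\rho]$, and with $R=-R$ in case (T). Assume that the restrictions of $X,\psi$ to $J_\rho$ satisfy the hypotheses of part 1 of Theorem \ref{thm2}, with $R$ in place of $Q_L$. Then the functions $b,d$ of \eqref{bd}, restricted to $[0,\rho]$, extend to functions in $A^\infty(R)$. If $R=Q_L$, then $\Lambda\varphi\in A^\infty(Q_L)$.

Under \eqref{equil}, if $\Gamma_\varphi$ is close to $0$ in $A^\infty(Q_1)^2$, these hypotheses hold with $R=Q_L$. Moreover, $x_0\to0$, $L\to1$ and $\Lambda\varphi(L\,\cdot)\to0$ in $A^\infty(Q_1)$ as $\Gamma_\varphi\to0$.
\end{proposition}

\begin{proof}
By analytic continuation, $F_q(\jmath)=X'^2$ on $\overline R$. Let $\psi_1:=F(\jmath)$, and consider the equation in $h$
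\[
\psi_1+\zeta_3=F\Big(X,\ \psi+\zeta_1,\ \frac{\psi'+\zeta_2}{X'},\ \frac{h}{X'^2}-\frac{X''(\psi'+\zeta_2)}{X'^3}\Big).
\]
It holds for $\zeta=0$, $h=\psi''$, and the derivative of its right-hand side in $h$ is then $1$. Its solution $h=H(z;\zeta)$ extends the function $H$ of \eqref{norm}. It is smooth for $z\in\overline R$ and $\zeta$ small, and holomorphic for $z\in R$.

For $\lambda\in\overline R\setminus\{0\}$, consider on $J_1$ the datum
\be\label{rayd}
\Big(\psi(\lambda\sigma),\ \ \lambda^2\psi_1(\lambda\sigma),\ \ \lambda^2H\big(\lambda\sigma;\zeta_1,\zeta_2/\lambda,\zeta_3/\lambda^2\big)\Big).
\ee
Its formal solution has the coefficients $\lambda^{2k}\psi_k(\lambda\sigma)$, so it is compatible. By Proposition \ref{prop:direct}, it has a unique solution $B^\lambda$ in $\Delta_1$, which is smooth in $(\lambda,\sigma,s)$. For $\lambda\in R$, the datum is holomorphic in $\lambda$. Hence $Y:=\partial B^\lambda/\partial\bar\lambda$ satisfies the hypotheses of Lemma \ref{lem:uniq}(a), and $Y=0$. The functions
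\[
\tilde b(\lambda):=B^\lambda(0,1),\qquad \tilde d(\lambda):=\frac{B^\lambda_\sigma(0,1)}{\lambda X'(0)}
\]
are therefore holomorphic on $R\setminus\{0\}$ and smooth on $\overline R\setminus\{0\}$.

By uniqueness, $B^{\varrho\lambda}(\sigma,s)=B^\lambda(\varrho\sigma,\varrho s)$ for $0<\varrho\le1$. It follows that $\tilde b,\tilde d$ are bounded near $0$, so that they belong to $A^\infty(R)$. In the same way, they coincide with $b,d$ on $(0,\rho]$. Their Taylor series at $0$ are thus even. If $R=Q_L$, they coincide with $b,d$ on $[-L,L]$.

Assume \eqref{equil} and let $\Gamma_\varphi\to0$. Then $x_0=X(0)\to0$, and $\jmath(Lz)\to(z,0,0,0)$ with all derivatives on $\overline{Q_1}$. The identity $(\partial_zX(Lz))^2=L^2F_q(\jmath(Lz))$ gives $L\to1$. The hypotheses thus hold with $R=Q_L$. The family \eqref{rayd}, with $\lambda=Lz$ and $z\in\mathcal K$, converges to the family attached to the state $0$, whose solutions vanish. By Proposition \ref{prop:direct}, $\tilde b(L\,\cdot)$ and $\tilde d(L\,\cdot)$ tend to $0$ in $C^\infty(\mathcal K)$. By the maximum principle, they tend to $0$ in $A^\infty(Q_1)$.
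\end{proof}

\begin{corollary}\label{cor:iii}
Condition (iii) of Theorem \ref{thm1} implies $\Lambda\varphi\in A^\infty(Q_L)$.
\end{corollary}

\begin{proof}
For $\rho<L$, the functions $X$ and $\psi$ are real analytic on $J_\rho$, so that Proposition \ref{prop:forth} applies with a thin rectangle. Hence the even functions $b,d$ are real analytic on $(-L,L)$, and so is $\Lambda\varphi$. Its Taylor series is \eqref{series}. It therefore coincides on $[-L,L]$ with the function in (iii).
\end{proof}

\subsection{Two lemmas on the heat equation}

\begin{lemma}\label{lem:wick}
Let $W\in A^\infty(Q_L)$, $c\ge0$ and $T>0$. There is a smooth solution of $w_t=w_{ss}$ on
\[
\mathcal T:=\{-T\le t\le0,\ |s|\le L+c|t|\}
\]
with $w(\cdot,0)=W$. It depends linearly and continuously on $W$, locally uniformly in $L$.
\end{lemma}

\begin{proof}
Extend $W|_{[-iL,iL]}$ to a smooth function $g$ on $i\R$ with compact support. For $\tau=-t>0$, set
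\[
w(s,t):=\frac1{i\sqrt{4\pi\tau}}\int_{i\R}e^{(s-\zeta)^2/(4\tau)}g(\zeta)\,d\zeta .
\]
Then $w_t=w_{ss}$, and $\partial_s^nw$ is given by the same formula with $d^ng/d\zeta^n$ in place of $g$.

Let $(s,t)\in\mathcal T$, and let $s_*$ be the point of $[-L,L]$ nearest to $s$. By Cauchy's theorem, we may replace $[-iL,iL]$ by the two segments joining $\pm iL$ to $s_*$. On the whole new contour, $\re(s_*-\zeta)^2\le0$. As $|s-s_*|\le c\tau$, we obtain $\re(s-\zeta)^2\le C\tau$ on the support of the integrand. Hence $|\partial_s^nw|\le C_n\tau^{-1/2}$ for every $n$.

Integrating $\partial_t\partial_s^nw=\partial_s^{n+2}w$ from $t=-T$, we find that all derivatives of $w$ are bounded, each by finitely many seminorms of $W$. So $w$ is smooth on $\mathcal T$. Finally, if $|s|<L$, then $\re(s-\zeta)^2\le-\delta|s-\zeta|^2$ on the contour for some $\delta>0$. The kernel has integral $1$ and concentrates at $\zeta=s$, so that $w(s,0)=W(s)$.
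\end{proof}

\begin{lemma}\label{lem:null}
Let $T>0$ and $v_0\in C^\infty([-\rho,\rho])$. There is a smooth solution of $v_t=v_{ss}$ on $\R\times[-T,0]$ with $v(\cdot,-T)=v_0$ on $[-\rho,\rho]$ and $v(\cdot,0)=0$. It depends linearly and continuously on $v_0$.
\end{lemma}

\begin{proof}
This is the construction of \cite{MRR14}. Let $V$ be the free evolution on $\R$, from time $-T$, of a compactly supported extension of $v_0$. Let $\chi(t)$ be Gevrey of order $3/2$, equal to $1$ for $t\le-T/2$ and to $0$ near $t=0$. The functions $y:=\chi V(0,\cdot)$ and $z:=\chi V_s(0,\cdot)$ are Gevrey of order $3/2$ on $[-3T/4,0]$, with bounds proportional to $\sup|v_0|$ and to the sup norm of its extension. On that time interval, the series
\[
v:=\sum_{k\ge0}\Big(y^{(k)}(t)\frac{s^{2k}}{(2k)!}+z^{(k)}(t)\frac{s^{2k+1}}{(2k+1)!}\Big)
\]
converges locally uniformly with all its derivatives and solves the heat equation. It equals $V$ for $t\le-T/2$, since $V(\cdot,t)$ is entire. We take $v:=V$ on $[-T,-3T/4]$.
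\end{proof}

In both lemmas, by taking real, even or odd parts, we may assume that the solution is real and has the right parity whenever the data do.

\subsection{Proof of Theorem \ref{thm1}}
We have proved (i)$\Rightarrow$(iii), and (ii)$\Rightarrow$(i) is obvious. By Corollary \ref{cor:iii}, it remains to show that
\be\label{goal}
\Lambda\varphi\in A^\infty(Q_L)\quad\Longrightarrow\quad\text{(ii)} .
\ee

\emph{Step 1: a trajectory ending at $\varphi$.} Let $u(t)$ be any smooth curve with $u(0)=\varphi$ and $u_t(0)=\varphi_1$ on $I$. At the controlled endpoints $x$, the derivative of $\sigma_{u(t)}(x)$ at $t=0$ depends only on $\varphi$. Fix $c$ larger than the moduli of these derivatives.

Construct $\Psi$ and $w^0$ around $\varphi$, with $S'>L+c$. Let $w$ be given by Lemma \ref{lem:wick} for $W=\Lambda\varphi$ and $T=1$. The function $w-w^0$ on $\mathcal T$ vanishes at $t=0$. Extending it in the variable $s/(L+c|t|)$ and adding $w^0$, we obtain a smooth real function $\bar w$ on $[-S,S]\times[-1,0]$, of the right parity, such that
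\[
\bar w=w\ \text{ on }\mathcal T,\qquad \bar w(\cdot,0)=w^0 .
\]
For small $T$, the curve $\bar u(t):=\Psi(\bar w(t))$ is defined on $[-T,0]$, and $\bar u(0)=\varphi$ on $I$. By ($\Psi3$) at $t=0$, we have $\bar u_t(0)=\varphi_1$ on $I$. Hence, for $T$ small enough, $u=\bar u$ satisfies
\be\label{speed}
\Big|\frac{d}{dt}\sigma_{u(t)}(x)\Big|<c\qquad\text{for }t\in[-T,0]\text{ and each controlled endpoint }x.
\ee
This gives $\max_I|\sigma_{\bar u(t)}|\le L+c|t|$. By ($\Psi3$), $\bar u$ is a trajectory.

\emph{Step 2: perturbation of the initial state.} Recall that $\bar u(t)$ is defined on the larger interval $I'$. Fix $\rho'>L$ with $J_{\rho'}\subset\sigma_{\bar u(0)}(I')$, and $\rho'$ not the largest such number. For $T$ small, the same is true of $\bar u(-T)$, and $L+cT<\rho'$.

Let $u_0$ be a state on $I$ close to $\bar u(-T)$. Extending $u_0-\bar u(-T)$, we obtain an extension $\tilde u_0$ of $u_0$ to $I'$ that is close to $\bar u(-T)$. By ($\Psi1$) and the continuity of $\Lambda$, the function
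\[
v_0:=\Lambda\tilde u_0-\bar w(\cdot,-T)
\]
is small in $C^\infty([-\rho',\rho'])$. Let $v$ be given by Lemma \ref{lem:null}, and set $u(t):=\Psi(\bar w(t)+v(t))$.

The curve $u$ is $C^\infty$-close to $\bar u$, so it satisfies \eqref{speed}. On $I$ we have $u(0)=\varphi$, and $u(-T)=u_0$ by ($\Psi2$). Since $\bar w+v$ solves the heat equation on $\mathcal T$, $u$ is a trajectory by ($\Psi3$). This proves \eqref{goal}, and Theorem \ref{thm1}.\qed

\subsection{End of the proof of Theorem \ref{thm2}}
Part 1 follows from Proposition \ref{prop:forth} and \eqref{goal}.

For part 3, let $T>0$ be arbitrary. We construct $\Psi$ around the solution $(\sigma,1,0,0)$ of $(S_1)$, with $\rho$ slightly larger than $1$ and $S'>T+2$. Let $(u_0,\Gamma_\varphi)\to0$. By Proposition \ref{prop:forth}, $x_0\to0$, $L\to1$ and $\Lambda\varphi(L\,\cdot)\to0$ in $A^\infty(Q_1)$. Lemma \ref{lem:wick} with $W=\Lambda\varphi$ and $c=1$ gives a function $w$ on $\mathcal T$. It has an extension $\bar w$ of the right parity that tends to $0$ in $C^\infty([-S,S]\times[-T,0])$.

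Let $\tilde u_0\to0$ be an extension of $u_0$ to $I'$, and fix $\rho'>1$ close to $1$. Define $v_0$, $v$ and $u=\Psi(\bar w+v)$ as in Step 2. Then $u\to0$ in $C^\infty$, so that \eqref{speed} eventually holds with $c=1$. By ($\Psi2$), $u(-T)=u_0$ and $u(0)=\varphi$ on $I$. By ($\Psi3$), $u$ is a trajectory.\qed

\begin{corollary}\label{cor}
Assume \eqref{equil}, and let $T>0$ and $r>1$. Every state that is holomorphic and uniformly small enough on $Q_r$ can be reached in time $T$ from every small enough state. On the other hand, if $0<a<1$, there is a neighborhood of $0$ in $C^\infty(I\times[0,T])$ in which no trajectory ends at $\varepsilon/(x^2+a^2)$, for any $\varepsilon\ne0$.
\end{corollary}

\begin{proof}
If $\varphi$ is small on $Q_r$, then $\sigma_\varphi$ is holomorphic and close to the identity on a fixed neighborhood of $\overline{Q_1}$. The same is true of its inverse $X$. Thus $\Gamma_\varphi$ is small in $A^\infty(Q_1)^2$, and part 3 of Theorem \ref{thm2} applies.

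If a small trajectory ends at $\varepsilon/(x^2+a^2)$, part 2 shows that $X$ and $\psi$ are holomorphic on $Q_L$, with $X$ close to the identity. By Rouch\'e's theorem, $X$ takes the value $ia$. This contradicts the identity $(X^2+a^2)\psi=\varepsilon$.
\end{proof}

\section{Further comments}\label{sec:com}

The transform preserves the Cauchy data at the base point: $w(0,t)=u(x_0,t)$ and $w_s(0,t)=u_x(x_0,t)$. Locally in time, the flat outputs of \eqref{eq} are therefore those of the linear heat equation. In condition (iii), the nonlinearity enters only through the recursion for the $\varphi_k$ and through the length $L(\varphi)$.

Two limitations should be kept in mind. First, we work with smooth controls, which is why $A^\infty(Q_L)$ appears in place of the Bergman space of \cite{HO}. Second, Theorem \ref{thm1} identifies all final values of trajectories, but an arbitrary time and an initial state prescribed in advance are treated only near an equilibrium. The following questions are not answered here.
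\begin{enumerate}
\item What is the range of $\Lambda$? By Theorem \ref{thm3}, steering a given large state to a given target amounts to controlling the heat equation while remaining in this range.
\item Is there a version of Theorem \ref{thm1} for controls of finite Sobolev regularity, with Bergman--Sobolev spaces on $Q_L$?
\item What replaces $Q_L$ for the porous medium equation when the state vanishes somewhere?
\end{enumerate}

\appendix
\section{Existence results for the wave equation}

\subsection{Proof of Proposition \ref{prop:direct}}
\emph{Reduction to flat functions.} Let $\chi\in C_0^\infty(\R)$ be even and equal to $1$ near $0$. As in Borel's lemma, if $\varepsilon_k\to0$ fast enough, then
\[
B^0:=\sum_{k\ge0}\chi(s/\varepsilon_k)\,\psi_k(\sigma)\,e_k(s)
\]
is smooth in $(\sigma,s)$ and in the parameter. It satisfies the boundary condition whenever the datum is compatible. Let
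\[
V^0:=(B^0-\psi_0,\ B^0_\sigma-\psi_0',\ B^0_{ss}-\psi_1),\qquad f_0:=H^\star(\sigma;V^0)-B^0_{\sigma\sigma}.
\]
Then $V^0(\sigma,0)=0$, and $f_0$ vanishes to infinite order at $s=0$. We look for $B=B^0+Z$. By \eqref{datum}, the equation becomes
\be\label{Z}
Z_{\sigma\sigma}-Z_{ss}=f(Z,Z_\sigma),
\ee
where
\[
f(Z,E):=f_0+H^\sharp\big(\sigma;V^0+(Z,E,Z_{ss})\big)-H^\sharp(\sigma;V^0)+\partial_{\zeta_1}H(\sigma;0)Z+\partial_{\zeta_2}H(\sigma;0)E .
\]

Let $\mathcal X_j$ be the space of continuous maps $J\to\A_j$ whose $s$-derivatives of order at most $j$ vanish at $s=0$, with the norm $\sup_\sigma\|\cdot\|_j$. Fix $m\ge10$. By Lemma \ref{lem:para} with $j=m-2$, $f$ maps $\mathcal X_m\times\mathcal X_{m-1}$ into $C(J;\A_{m-1})$. It is bounded and Lipschitz on a ball around $0$, and the radius and the bounds are independent of $\gamma$ and of the parameter.

In fact, $f$ takes its values in $\mathcal X_{m-1}$. Indeed, if $Z$ and $E$ vanish near $s=0$, then $f(Z,E)=f_0$ near $s=0$, and such pairs are dense.

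\emph{The linear problem.} Let $f\in\mathcal X_{m-1}$. Extend it evenly in $\sigma$ in case (N), oddly in case (D), and then by zero in all cases. For $\sigma\in J$ and $s\ge0$, set
\[
Z(\sigma,s):=-\frac12\int_0^s\!\int_{|y|\le s-\xi}f(\sigma+y,\xi)\,dy\,d\xi ,
\]
and extend $Z$ evenly in $s$. Then $Z_{\sigma\sigma}-Z_{ss}=f$ on $J\times[-S,S]$, and $Z$ satisfies the boundary condition. For $s\ge0$,
\[
Z_s=-\frac12\int_{-s}^sf(\sigma+y,s-|y|)\,dy,\qquad Z_\sigma=-\frac12\int_{-s}^s\operatorname{sgn}(y)f(\sigma+y,s-|y|)\,dy .
\]
Since $f\in\mathcal X_{m-1}$, these formulas may be differentiated $m-1$ times in $s$ without boundary terms. Furthermore,
\[
e^{-\gamma s^2}\int_0^se^{\gamma\xi^2}d\xi\le\int_0^se^{-\gamma(s-\xi)^2}d\xi\le\gamma^{-1/2}.
\]
Hence $\mathcal E:f\mapsto(Z,Z_\sigma)$ maps $\mathcal X_{m-1}$ into $\mathcal X_m\times\mathcal X_{m-1}$, with norm at most $C\gamma^{-1/2}$.

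\emph{Existence.} For $\gamma$ large, $\mathcal E\circ f$ is a contraction of the above ball into itself. It is smooth with respect to $(Z,E)$ and to the parameter, by \eqref{calc} and Lemma \ref{lem:para}. Its fixed point therefore depends smoothly on the parameter, and it is real for real data.

The norm of any fixed element of $\mathcal X_{10}\times\mathcal X_9$ tends to $0$ as $\gamma\to\infty$. Thus $\mathcal E\circ f$ has at most one fixed point in that whole space, and the fixed points obtained for the different values of $m$ coincide. So $Z$ and $Z_\sigma$ are smooth in $s$ and in the parameter. Smoothness in $\sigma$ follows from \eqref{Z} by induction. This proves part 1.

\emph{Uniqueness and continuity.} For two solutions with the same datum, the arguments of $H^\star$ vanish at $s=0$. By the mean value formula and \eqref{datum}, their difference satisfies the hypotheses of Lemma \ref{lem:uniq}(a), and is zero in $\Delta_\rho$.

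For the continuity we use a device from \cite{KM}. Let $\mathbf d_n\to\mathbf d$ be compatible families of data. It suffices to prove convergence along a subsequence of any subsequence, so we may assume $\|\mathbf d_n-\mathbf d\|_{C^n}\le2^{-n^2}$. Take $\eta\in C_0^\infty((3/4,3/2))$ with $\eta(1)=1$. As the conditions \eqref{datum} are affine,
\[
\mathbf d+\sum_n\eta(2^n\theta)(\mathbf d_n-\mathbf d),\qquad\theta\in[0,1],
\]
is a smooth family of data. It equals $\mathbf d_n$ at $\theta=2^{-n}$ and $\mathbf d$ at $\theta=0$. Part 1 gives solutions that are smooth in $\theta$. By uniqueness, they coincide in $\Delta_\rho$ with the solutions for $\mathbf d_n$ and $\mathbf d$ at these values of $\theta$. The convergence follows.\qed

\subsection{Proof of Proposition \ref{prop:side}}
\emph{A semilinear system.} We take $\gamma=0$, and use the unknown $y:=(X,\kappa,B,E)$, where $E:=\kappa P$, in the space $\mathcal Y_m:=\C^2\times\A_m\times\A_{m-1}$, $m\ge10$. Set $V:=(X,B,E/\kappa,B_{ss})$ and
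\begin{align*}
\beta&:=\partial_rG_\lambda(V(0)),\qquad N:=G_\lambda^\star(V)-\beta B_{ss},\\
\mu&:=-\frac{\kappa^3}2\,\nabla\partial_rG_\lambda(V(0))\cdot\big(\kappa,\ E(0),\ \kappa G_\lambda(V(0)),\ E_{ss}(0)\big),
\end{align*}
where $(0)$ denotes evaluation at $s=0$. By Lemma \ref{lem:para}, $N\in\A_{m-1}$ and $\mu\in\C$ are holomorphic functions of $(\lambda,y)$. They are defined as long as $\kappa\neq0$ and $V(0)$ lies in the domain of $G_\lambda$.

Differentiating the constraint $\kappa^2\beta=1$, we see that a solution of $(S_\lambda)$ satisfies
\be\label{semi}
X'=\kappa,\qquad\kappa'=\mu,\qquad B_\sigma=E,\qquad E_\sigma=B_{ss}+\frac\mu\kappa E+\kappa^2N .
\ee
Conversely, let $y$ be a smooth solution of \eqref{semi}, and put $\nu:=\beta-\kappa^{-2}$ and $P:=E/\kappa$. A direct computation gives
\[
P_\sigma=\kappa G_\lambda^\star(V)-\kappa\nu B_{ss},\qquad\nu'=-\kappa\,B_{ss}(0)\,\partial_p\partial_rG_\lambda(V(0))\,\nu .
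\]
If $\nu=0$ at $\sigma=0$, then $\nu\equiv0$ and $(S_\lambda)$ holds. We write \eqref{semi} as
\[
y'=\mathcal Dy+\mathcal N_\lambda(y),\qquad\mathcal Dy:=(0,0,E,B_{ss}),
\]
where $\mathcal N_\lambda$ maps an open subset of $\mathcal Y_m$ holomorphically into $\mathcal Y_m$.

\emph{Uniqueness.} Suppose that two solutions agree for $0\le\sigma\le\sigma_*<\rho$. Let $e(\sigma)$ be the $\mathcal Y_{10}$ norm of their difference on the interval $|s|\le\rho-\sigma$. The Lipschitz bound of Lemma \ref{lem:para} is uniform in the length of this interval. D'Alembert's formula thus gives $e(\sigma)\le C\int_{\sigma_*}^\sigma e$ for $\sigma$ slightly larger than $\sigma_*$, whence $e=0$ there. The same argument applies for $\sigma\le0$, and part 1 follows.

\emph{Existence.} Let $\chi(s)$ be smooth, even, supported in $(-S,S)$ and equal to $1$ on $[-S',S']$. It acts by multiplication on the last two components of $y$. Let $y^0$ be the given solution in part 3. We solve
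\be\label{cut}
z'=\mathcal Dz+\chi\big(\mathcal N_\lambda(y^0+z)-\mathcal N_{\lambda_0}(y^0)\big),\qquad z(0)=\chi\big(y(0)-y^0(0)\big),
\ee
in the closed subspace of $\mathcal Y_m$ formed by the $2S$-periodic functions. By d'Alembert's formula, $\mathcal D$ generates a strongly continuous group on this subspace. For part 2, we omit $y^0$ and $\mathcal N_{\lambda_0}(y^0)$. In both cases, $y^0+z$ solves \eqref{semi} for $|s|\le S'$.

Picard iteration (see \cite[Chapter 6]{Paz}) and the implicit function theorem give the usual conclusions. Mild solutions of \eqref{cut} exist locally and are unique. The set of $(\lambda,z(0))$ for which the solution exists on $J$ is open, and on this set the solution is a holomorphic function of $(\lambda,z(0))$. In part 3, this set contains $(\lambda_0,0)$, with the solution $z=0$. Real data give real solutions.

It remains to see that the interval of existence does not depend on $m$. Let $z$ be a solution in $\mathcal Y_m$ on a compact interval, with $z(0)\in\mathcal Y_{m+1}$. Then $V$ stays in a compact subset of the domain of $G_\lambda^\star$ in $\A_{m-2}^4$. By \eqref{tame} with $j=m-1$, as long as $z$ remains in $\mathcal Y_{m+1}$,
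\[
\|\mathcal N_\lambda(y^0+z)\|_{\mathcal Y_{m+1}}\le C\big(1+\|z\|_{\mathcal Y_{m+1}}\big).
\]
By Gronwall's lemma, $z$ and the nonlinear term are bounded in $\mathcal Y_{m+1}$. By Duhamel's formula, $z$ has a limit in $\mathcal Y_{m+1}$ at the end of any such interval, and can be continued. Hence $z$ is a solution in $\mathcal Y_{m+1}$ on the whole interval.

For smooth data, the solution obtained with $m=10$ thus lies in every $\mathcal Y_m$, and it is smooth in $\sigma$ by \eqref{cut}. This proves parts 2 and 3.\qed

\end{document}
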